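# Sharp constants in the noncommutative maximal ergodic inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p\le 2$ and $q=p/(p-1)$. We show that the best constant in the Junge–Xu maximal ergodic inequality equals $1/\sin^2(\frac{\pi}{2q})$ whenever $q$ is an integer. For every real $q\ge2$ it is at least this number and exceeds it by less than $1$. In particular it is $4q^2/\pi^2+O(1)$. The same statements hold for the noncommutative Doob inequality. They also hold for arbitrary positive contractions on a single noncommutative $L_p$-space, where the best previous bound was exponential in $q$.

## 1. Introduction

Throughout, $1<p<\infty$ and $q=p/(p-1)$. For a semifinite von Neumann algebra $(\mathcal M,\tau)$, $L_p(\mathcal M)$ is the usual noncommutative $L_p$-space. For a general von Neumann algebra it is Haagerup's space, and $\tau$ then denotes the trace functional on $L_1(\mathcal M)$. The ergodic averages of a map $T$ are
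$$M_n(T)=\frac1{n+1}\sum_{k=0}^nT^k .$$

We say that a family $(S_n)$ of positive maps on $L_p(\mathcal M)$ satisfies the *maximal inequality with constant $c$* if for every $x\in L_p^+(\mathcal M)$ there is $a\in L_p^+(\mathcal M)$ such that
$$S_nx\le a\quad\text{for all }n,\qquad \|a\|_p\le c\|x\|_p .$$
We study three best constants.

* $C_p$ is the best constant for $(M_n(T))_n$, where $\mathcal M$ is any semifinite algebra and $T$ is any positive contraction of $\mathcal M$ with $\tau\circ T\le\tau$. This is the constant in the main theorem of Junge and Xu [JX2, Theorem 0.1(i)].
* $A_p$ is the best constant for $(M_n(T))_n$, where $\mathcal M$ is any von Neumann algebra and $T$ is any positive contraction of the single space $L_p(\mathcal M)$.
* $D_p$ is the best constant for increasing sequences of trace preserving conditional expectations on semifinite algebras. This is the constant in Junge's Doob inequality [J].

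### Previously known results

For commutative algebras all three constants equal $q$. For $A_p$ this is Akcoglu's theorem [Ak].

Junge and Xu proved that $D_p\le C_p$ and that both are of order $q^2$ as $p\to1$, up to unspecified absolute factors [JX1, JX2]. Sukochev and Zhou [SZ] proved that $D_p=q$ for $p\ge2$.

Hong, Ray and Wang [HRW] proved the maximal inequality for several classes of positive $L_p$-contractions and asked whether it holds for all of them. Ghorui, Hong and Ray [GHR] recently proved that it does, on semifinite algebras. They obtain the sharp constant $q$ for $p\ge2$. For $1<p<2$ they use an inequality of Hong, Li, Ricard and Wang [HLRW] and obtain the bound
$$\frac{e^4}{\pi}\,(c_0e^2)^{q},$$
where $c_0\ge1$ is an absolute constant [GHR, Remark 3.2].

Thus the open range is $1<p<2$. To our knowledge, none of the three constants was known at any point of this range. The leading coefficient of $C_p$ and $D_p$ as $p\to1$ was also unknown, and so was the order of growth of $A_p$.

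### New results

For $q\ge2$ let $d=\operatorname{dist}(q,\mathbb Z)\in[0,\frac12]$ and put
$$K(q)=\left(\frac{\cos\frac{\pi}{2q}+\cos\frac{(1-2d)\pi}{2q}}{\sin\frac{\pi}{q}}\right)^{2}.$$

**Theorem 1.** *Let $1<p\le2$. Then*
$$\frac1{\sin^2\frac{\pi}{2q}}\le D_p\le C_p\le A_p\le K(q).\tag{1}$$
*Moreover:*

**(a)** *If $q$ is an integer, then*
$$D_p=C_p=A_p=\frac1{\sin^2\frac{\pi}{2q}} .$$

**(b)** *For every $q\ge2$, the two ends of (1) differ by less than $1$. In particular*
$$\frac{4}{\pi^2}\Big(\frac p{p-1}\Big)^2\le D_p\le C_p\le A_p\le \frac{4}{\pi^2}\Big(\frac p{p-1}\Big)^2+2 .$$

**(c)** *For every $q\ge 2$,*
$$1\le C_p\sin^2\frac{\pi}{2q}\le\exp\Big(\frac{\pi^2}{36\lfloor q\rfloor^2}\Big)<1.071 .$$

For example, the best constants at $p=\frac32,\frac43,\frac54$ are $4$, $4+2\sqrt2$ and $6+2\sqrt5$. The commutative values are $3$, $4$ and $5$.

We do not determine the exact values when $q>2$ is not an integer. We also do not study the constant for powers of symmetric maps in [JX2, Theorem 0.1(ii)].

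The upper bound in (1) comes from the following inequality, which involves no dynamics.

**Theorem 2.** *Let $q\ge2$ and let $\mathcal M$ be any von Neumann algebra. If $0\le z_1\le\dots\le z_N$ and $y_1,\dots,y_N\ge0$ belong to $L_q(\mathcal M)$, then*
$$q\sum_{k=1}^N\tau(z_k^{q-1}y_k)\le K(q)\,\|z_N\|_q^{q-1}\,\Big\|\sum_{k=1}^Ny_k\Big\|_q.\tag{2}$$
*The constant is best possible when $q$ is an integer.*

For $q\le2$ the function $t^{q-1}$ is operator monotone, so (2) holds with constant $q$. For $q>2$, inequality (2) with an exponential constant is the dual form of [GHR, Lemma 2.3].

### Method and credits

The new ingredient is the proof of Theorem 2. Put $v_k=y_k+\dots+y_N$ and $v_{N+1}=0$. The left side of (2) is the derivative at $s=0$ of
$$\sum_{k=1}^N\tau\big((z_k+sv_k)^q-(z_k+sv_{k+1})^q\big).$$
We continue this function analytically to negative $s$. There the $2N$ operators that occur in it form a single increasing chain, and this confines its values to an explicit parallelogram. What remains is a scalar extremal problem of Markov–Bernstein type. We treat it with the classical Chebyshev–Bernstein device of passing from a function $\Psi$ to $\Psi\pm\sqrt{\Psi^2-\Pi}$, for a suitable $\Pi$.

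The other steps use known ideas, and we include their short proofs.

* The passage from (2) to ergodic averages is the telescoping argument of [GHR], which was motivated by [AM].
* The inequality $D_p\le C_p$ is due to Neveu and Dang-Ngoc; see [Da] and [JX2, Lemma 4.2].
* The lower bound in (1) combines the triangular truncation example of [JX1] with the Gohberg–Krupnik lower bound for the Riesz projection [GK].

The exact norms of the Riesz projection and of triangular truncation were found by Hollenbeck and Verbitsky [HV] and by Long [L], respectively. We do not use these two results.

## 2. Preliminaries

### Trace inequalities

For $a,b\in L_q^+(\mathcal M)$, the inequalities of Hölder and Young give $q\tau(a^{q-1}b)\le(q-1)\|a\|_q^q+\|b\|_q^q$. Hence
$$q\tau\big(b^{q-1}(a-b)\big)\le\|a\|_q^q-\|b\|_q^q\le q\tau\big(a^{q-1}(a-b)\big).\tag{3}$$

The duality map $a\mapsto a^{q-1}$ is continuous from $L_q^+(\mathcal M)$ to $L_p(\mathcal M)$, because $L_p(\mathcal M)$ is uniformly convex [FK, §5]. So (3) gives, for $z,y\in L_q^+(\mathcal M)$,
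$$\|z+sy\|_q^q=\|z\|_q^q+sq\,\tau(z^{q-1}y)+o(s)\qquad(s\downarrow0).\tag{4}$$

Let $w=w_+-w_-$ be the Jordan decomposition of a selfadjoint element of $L_q(\mathcal M)$. Then $\|w_+\|_q=\sup\{\tau(wb):b\ge0,\ \|b\|_p\le1\}$. Therefore
$$w\le w'\quad\Longrightarrow\quad\|w_+\|_q\le\|w'_+\|_q\ \text{ and }\ \|w_-\|_q\ge\|w'_-\|_q.\tag{5}$$

### Duality

The next lemma is due to Junge [J]; see also [JX2, Proposition 2.1].

**Lemma 3.** *Let $(x_n)$ be a family in $L_p^+(\mathcal M)$ and let $c\ge0$. There is $a\in L_p^+(\mathcal M)$ with $\|a\|_p\le c$ and $x_n\le a$ for all $n$ if and only if*
$$\sum_n\tau(x_nf_n)\le c\Big\|\sum_nf_n\Big\|_q$$
*for all finitely supported families $(f_n)$ in $L_q^+(\mathcal M)$.*

*Proof.* Necessity follows from Hölder's inequality. For sufficiency, weak compactness of the ball of $L_p(\mathcal M)$ allows us to assume that the family is finite. The convex set
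$$\{(a-b_n)_n:\ a=a^*,\ \|a\|_p\le c,\ b_n\ge0\}$$
is weakly closed, since it is the sum of a weakly compact set and a weakly closed cone. Suppose that it does not contain $(x_n)$. Then some selfadjoint family $(f_n)$ in $L_q(\mathcal M)$ separates them strictly. Since the $b_n\ge0$ are arbitrary, each $f_n$ is positive. The separation then reads $\sum\tau(x_nf_n)>c\|\sum f_n\|_q$, contrary to the hypothesis. ∎

Thus $(S_n)$ satisfies the maximal inequality with constant $c$ if and only if
$$\Big\|\sum_nS_n^*f_n\Big\|_q\le c\Big\|\sum_nf_n\Big\|_q\tag{6}$$
for all finitely supported positive families $(f_n)$. Lemma 3 also shows that it suffices to consider finite subfamilies, and that the maximal inequality with a given constant passes to strong limits of the maps $S_n$.

### Powers of operators with positive imaginary part

**Lemma 4.** *Let $q\ge 1$ and $\mathcal U=\{w\in\mathcal M:\operatorname{Im}w\ge0\}$. There is a norm continuous map $w\mapsto w^q$ from $\mathcal U$ to $\mathcal M$ with the following properties.*

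1. *$\|w^q\|\le c_q\|w\|^q$, where $c_q$ depends only on $q$.*
2. *If $w=w^*$, then $w^q=w_+^q+e^{i\pi q}w_-^q$.*
3. *If $\zeta\mapsto w(\zeta)$ is holomorphic with values in $\mathcal U$, then $\zeta\mapsto w(\zeta)^q$ is holomorphic.*

*Proof.* For integer $q$ take the ordinary power. Otherwise write $q=n+\theta$ with $n$ an integer and $0<\theta<1$. Put $b=-iw$, so that $\operatorname{Re}b\ge0$, and use Balakrishnan's formula to define
$$w^q=e^{i\pi\theta/2}\,w^n\,\frac{\sin\pi\theta}{\pi}\int_0^\infty b(t+b)^{-1}t^{\theta-1}\,dt .$$
Since $\|(t+b)^{-1}\|\le1/t$, we have $\|b(t+b)^{-1}\|\le\min(2,\|w\|/t)$. So the integral converges uniformly on bounded subsets of $\mathcal U$. This gives continuity and properties 1 and 3.

For a real number $\lambda$, the formula gives $e^{i\pi\theta/2}\lambda^n(-i\lambda)^\theta$, with the principal branch. This equals $\lambda^q$ if $\lambda\ge0$, and $e^{i\pi q}|\lambda|^q$ if $\lambda<0$. Property 2 follows from the spectral theorem. ∎

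## 3. An extremal problem in the half-plane

Let $H=\{\zeta\in\mathbb C:\operatorname{Re}\zeta>0\}$. Powers of $\zeta\in\overline H$ are principal.

**Proposition 5.** *Let $q\ge2$. Let $\Psi$ be continuous on $\overline H$, holomorphic in $H$ and of at most polynomial growth, with $\Psi(\bar\zeta)=\overline{\Psi(\zeta)}$. Assume that:*

**(i)** *for each $t>0$ there are $\sigma_1,\sigma_2\in[-1,1]$ such that $\Psi(it)=\sigma_1+\sigma_2e^{i\pi q}t^{2q}$;*

**(ii)** *$\Psi(\varepsilon)=1+2\Lambda\varepsilon^2+o(\varepsilon^2)$ as $\varepsilon\downarrow0$.*

*Then $\Lambda\le K(q)$.*

*Proof.* We may assume $\Lambda>0$. Put
$$\Pi(\zeta)=1+2\cos(\pi q)\,\zeta^{2q}+\zeta^{4q},$$
and let $\lambda_1(\zeta),\lambda_2(\zeta)$ be the roots, in any order, of
$$\lambda^2-2\Psi(\zeta)\lambda+\Pi(\zeta)=0 .$$

**Step 1: the roots on the boundary.** We claim that for $t>0$,
$$\max_j|\lambda_j(\pm it)|^2\le W(t):=(1+t^{2q})\big(1+2|\sin\pi q|\,t^q+t^{2q}\big).\tag{7}$$
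By symmetry it suffices to treat $\zeta=it$. Fix $\Pi=\Pi(it)$ and a square root $\delta$ of $\Pi$. Regard $\Psi$ as a variable in the parallelogram described in (i), which may be degenerate.

Choose $u_1,u_2$ with $u_j^2=\lambda_j$ and $u_1u_2=\delta$. Then $(u_1\pm u_2)^2=2(\Psi\pm\delta)$, so the parallelogram law gives
$$|\lambda_1|+|\lambda_2|=|\Psi+\delta|+|\Psi-\delta| .$$
The right side is an even convex function of $\Psi$. The product $|\lambda_1||\lambda_2|=|\Pi|$ is fixed, so $\max_j|\lambda_j|$ is an increasing function of $|\lambda_1|+|\lambda_2|$. It is therefore enough to prove (7) at the two vertices $\Psi=1\pm e^{i\pi q}t^{2q}$.

Write such a vertex as $\Psi=1+\omega^2$, where $\omega=\rho e^{i\phi}$, $\rho=t^q$ and $e^{2i\phi}=\pm e^{i\pi q}$. For either sign,
$$\Pi=1+2\cos(2\phi)\,\omega^2+\omega^4,\qquad \Psi^2-\Pi=4\omega^2\sin^2\phi .$$
So the roots are $1+\omega^2\pm2\omega\sin\phi$. Multiplying by $e^{-i\phi}$, we find that their squared moduli are
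$$\big((1+\rho^2)\cos\phi\pm2\rho\sin\phi\big)^2+(1-\rho^2)^2\sin^2\phi=(1+\rho^2)\big(1+\rho^2\pm2\rho\sin2\phi\big).$$
Since $|\sin2\phi|=|\sin\pi q|$, this proves (7).

**Step 2: the roots near the origin.** We have $\Pi(\varepsilon)=1+o(\varepsilon^2)$. By (ii),
$$\Psi(\varepsilon)^2-\Pi(\varepsilon)=4\Lambda\varepsilon^2+o(\varepsilon^2).$$
Both $\Psi(\varepsilon)$ and $\Pi(\varepsilon)$ are real. Hence for small $\varepsilon>0$ the two roots are real and positive, and the larger one is
$$\lambda_+(\varepsilon)=1+2\sqrt\Lambda\,\varepsilon+o(\varepsilon).\tag{8}$$

**Step 3: the Poisson inequality.** Let $G$ be continuous on $\overline H$, holomorphic in $H$ and of polynomial growth. Then
$$\log|G(\varepsilon)|\le\frac1\pi\int_{\mathbb R}\frac{\varepsilon}{\varepsilon^2+t^2}\log|G(it)|\,dt .$$
This is standard for bounded $G$ [Ga, Chapter II]. The general case follows on dividing by a power of $1+\zeta$, because $\log|1+\zeta|$ is the Poisson integral of its boundary values.

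Apply this to $G_m=\lambda_1^m+\lambda_2^m$, which is a polynomial in $\Psi$ and $\Pi$. By (7), $|G_m(it)|\le2W(|t|)^{m/2}$. By Step 2, $G_m(\varepsilon)\ge\lambda_+(\varepsilon)^m$ for small $\varepsilon$. Divide the resulting inequality by $m$ and let $m\to\infty$. Since $W\ge1$, we obtain
$$\log\lambda_+(\varepsilon)\le\frac1\pi\int_0^\infty\frac{\varepsilon}{\varepsilon^2+t^2}\log W(t)\,dt\le\frac\varepsilon\pi\int_0^\infty\frac{\log W(t)}{t^2}\,dt .$$
Together with (8), this gives
$$2\sqrt\Lambda\le\frac1\pi\int_0^\infty\frac{\log W(t)}{t^2}\,dt.\tag{9}$$

**Step 4: the integral.** For $c>0$, integration by parts and the substitution $u=ct^q$ give
$$\int_0^\infty\frac{\log(1+ct^q)}{t^2}\,dt=c^{1/q}\int_0^\infty\frac{u^{-1/q}}{1+u}\,du=\frac{\pi c^{1/q}}{\sin(\pi/q)} .$$
By analytic continuation this holds for all $c\in\mathbb C\setminus(-\infty,0]$.

Put $\gamma=(1-2d)\pi/2$. Then $\cos\gamma=|\sin\pi q|$, so
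$$W(t)=|1+it^q|^2\,|1+e^{i\gamma}t^q|^2 .$$
Take real parts in the integral formula with $c=i$ and $c=e^{i\gamma}$. The right side of (9) is then
$$2\,\frac{\cos\frac{\pi}{2q}+\cos\frac\gamma q}{\sin\frac\pi q}=2\sqrt{K(q)} .$$
Hence $\Lambda\le K(q)$. ∎

## 4. Proof of Theorem 2

We prove (2) here. Its sharpness for integer $q$ is shown in §5.4.

### Bounded operators and finite trace

Assume first that $\tau$ is a finite trace and that all $z_k$ and $y_k$ are bounded. Put
$$v_k=\sum_{j=k}^Ny_j,\qquad v_{N+1}=0,\qquad \Lambda=q\sum_{k=1}^N\tau(z_k^{q-1}y_k).$$
If $z_N=0$ or $v_1=0$, there is nothing to prove. By homogeneity we may therefore assume $\|z_N\|_q=\|v_1\|_q=1$. We must show that $\Lambda\le K(q)$.

For $\zeta$ in the closed first quadrant, $\operatorname{Im}\zeta^2\ge0$, so the operators $z_k+\zeta^2v_j$ belong to $\mathcal U$. Using Lemma 4, define
$$F(\zeta)=\sum_{k=1}^N\tau\Big((z_k+\zeta^2v_k)^q-(z_k+\zeta^2v_{k+1})^q\Big).$$
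This function is continuous on the closed quadrant, holomorphic in its interior, of polynomial growth, and real on $[0,\infty)$. By Schwarz reflection it extends to a function that is continuous on $\overline H$ and holomorphic in $H$. By (4),
$$F(\varepsilon)=\Lambda\varepsilon^2+o(\varepsilon^2)\qquad(\varepsilon\downarrow 0).\tag{10}$$

Now let $\zeta=it$ with $t>0$. Put
$$w_k=z_k-t^2v_k,\qquad w_k'=z_k-t^2v_{k+1}.$$
The sequence $(z_k)$ increases and the sequence $(v_k)$ decreases, so
$$-t^2v_1\le w_1\le w_1'\le w_2\le w_2'\le\dots\le w_N\le w_N'=z_N.\tag{11}$$
By (5), along this chain $\tau(w_+^q)$ increases from $0$ to $1$, and $\tau(w_-^q)$ decreases from $t^{2q}$ to $0$. Summing only the increments from $w_k$ to $w'_k$, we find $\alpha,\beta\in[0,1]$ such that
$$\sum_k\tau\big((w_k')_+^q-(w_k)_+^q\big)=\alpha,\qquad \sum_k\tau\big((w_k)_-^q-(w_k')_-^q\big)=\beta t^{2q}.$$
Property 2 of Lemma 4 now gives
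$$F(it)=-\alpha+\beta e^{i\pi q}t^{2q}.\tag{12}$$

Set $\Psi(\zeta)=1+2F(\zeta)-\zeta^{2q}$. By (12) and (10),
$$\Psi(it)=(1-2\alpha)+(2\beta-1)e^{i\pi q}t^{2q},\qquad \Psi(\varepsilon)=1+2\Lambda\varepsilon^2+o(\varepsilon^2).$$
Proposition 5 yields $\Lambda\le K(q)$.

### Semifinite algebras

Both sides of (2) are continuous in the $z_k$ and $y_k$. Put $z_0=0$. Approximate each $z_k-z_{k-1}$ and each $y_k$ in $L_q(\mathcal M)$ by a bounded positive operator whose support has finite trace. The supremum $e$ of these supports has finite trace. Apply the previous case in $e\mathcal Me$ and pass to the limit.

### General algebras

Finitely many elements of $L_q^+(\mathcal M)$ are supported by a common $\sigma$-finite projection. So we may assume that $\mathcal M$ is $\sigma$-finite.

We use Haagerup's reduction theorem ([HJX, §§2–3], recalled in [JX2, §7.3]). It provides:

* a positive isometric embedding $L_q(\mathcal M)\subset L_q(\mathcal R)$, for a larger algebra $\mathcal R$;
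* positive contractive projections $\Phi_m$ on $L_q(\mathcal R)$ that converge strongly to the identity, and whose ranges are isometrically order isomorphic to $L_q$-spaces of finite traces.

By (4), the left side of (2) can be expressed through the norm alone, so these identifications preserve it. Apply the tracial case to $\Phi_mz_k$ and $\Phi_my_k$, and let $m\to\infty$. This proves (2). ∎

**Example.** For $q=3$ the proof needs no complex analysis. With $s=\zeta^2$, the function $F$ is a real polynomial $\Lambda s+bs^2+s^3$. By (12), its value at $s=-\mu<0$ lies in $[-1-\mu^3,0]$. Taking $\mu=\frac12$ gives $b\ge2\Lambda-4$, and taking $\mu=2$ gives $b\le\Lambda/2+2$. Hence $\Lambda\le4=K(3)$.

## 5. Proof of Theorem 1

A positive contraction $T$ of $\mathcal M$ with $\tau\circ T\le\tau$ extends to a positive contraction of every $L_p(\mathcal M)$ [JX2, Lemma 1.1]. So $C_p\le A_p$. We prove the other three inequalities in (1), and then (a)–(c).

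### 5.1. The bound $A_p\le K(q)$

We follow the telescoping argument of [GHR]. Let $T$ be a positive contraction of $L_p(\mathcal M)$. Then $S=T^*$ is a positive contraction of $L_q(\mathcal M)$. Given $f_0,\dots,f_{N-1}\in L_q^+(\mathcal M)$, put $z_0=0$ and
$$y_k=\sum_{n=N-k}^{N-1}\frac{f_n}{n+1},\qquad z_k=y_k+Sz_{k-1}\qquad(1\le k\le N).$$
Each $f_n$ occurs in exactly $n+1$ of the $y_k$. Therefore
$$\sum_{k=1}^Ny_k=\sum_{n=0}^{N-1}f_n,\qquad z_N=\sum_{j=0}^{N-1}S^jy_{N-j}=\sum_{n=0}^{N-1}M_n(S)f_n .$$
The sequence $(y_k)$ is increasing, and
$$z_{k+1}-z_k=(y_{k+1}-y_k)+S(z_k-z_{k-1}).$$
By induction, $0\le z_1\le\dots\le z_N$.

Since $S$ is a contraction, (3) gives
$$\|z_k\|_q^q-\|z_{k-1}\|_q^q\le\|z_k\|_q^q-\|Sz_{k-1}\|_q^q\le q\,\tau(z_k^{q-1}y_k).$$
Summing over $k$ and applying (2), we get
$$\|z_N\|_q^q\le K(q)\,\|z_N\|_q^{q-1}\,\Big\|\sum_nf_n\Big\|_q .$$
This is (6) for the family $(M_n(T))$, with $c=K(q)$.

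### 5.2. The bound $D_p\le C_p$

Let $E_1,\dots,E_N$ be increasing trace preserving conditional expectations, and put $E_0=0$. For an integer $m\ge2$ let
$$\lambda_1=1,\qquad \lambda_j=1-m^{2j-2N-3}\quad(2\le j\le N),\qquad\lambda_{N+1}=0.$$
Define
$$T_m=\sum_{j=1}^N(\lambda_j-\lambda_{j+1})E_j=\sum_{j=1}^N\lambda_j(E_j-E_{j-1}).$$
This is a convex combination of the $E_j$, so its averages satisfy the maximal inequality with constant $C_p$.

The maps $E_j-E_{j-1}$ are mutually orthogonal idempotents. Hence
$$M_n(T_m)=\sum_{j=1}^N\Big(\frac1{n+1}\sum_{l=0}^n\lambda_j^l\Big)(E_j-E_{j-1})+\frac{I-E_N}{n+1}.$$
Choose $n_k+1=m^{2N-2k+2}$. As $m\to\infty$, the number $(n_k+1)(1-\lambda_j)$ tends to $0$ if $j\le k$ and to $\infty$ if $j>k$. So the $j$-th coefficient tends to $1$ in the first case and to $0$ in the second. Thus $M_{n_k}(T_m)\to E_k$ for each $k$, and Lemma 3 gives $D_p\le C_p$.

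### 5.3. The lower bound for $D_p$

Let $r=2q$. In the algebra of $N\times N$ matrices, let $P_k=e_{11}+\dots+e_{kk}$ and
$$E_kx=P_kxP_k+\sum_{j>k}e_{jj}xe_{jj}.$$
These are increasing trace preserving conditional expectations. For a matrix $b$, let $\Delta b=\sum_kP_kbe_{kk}$ be its upper triangular part, and put $f_k=be_{kk}b^*$. Then
$$\sum_kf_k=bb^*,\qquad\sum_kE_kf_k\ge\sum_kP_kf_kP_k=(\Delta b)(\Delta b)^* .$$
So (6) gives
$$\|\Delta b\|_r^2\le D_p\|b\|_r^2.\tag{13}$$

For a trigonometric polynomial $g$, let $b_N(g)=(\hat g(k-j))_{j,k=1}^N$. Then $\Delta b_N(g)=b_N(P_+g)$, where $P_+$ is the Riesz projection. The matrix $b_N(g)$ differs from a circulant matrix with eigenvalues $g(e^{2\pi il/N})$, $1\le l\le N$, in a bounded number of bounded entries. Therefore
$$N^{-1/r}\|b_N(g)\|_r\to\|g\|_{L_r(\mathbb T)}\qquad(N\to\infty).$$
By (13), the norm of $P_+$ on $L_r(\mathbb T)$ is at most $D_p^{1/2}$.

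For $0<\alpha<1/r$ consider the function
$$h(\zeta)=\Big(\frac{1+\zeta}{1-\zeta}\Big)^\alpha$$
in the Hardy space $H^r$ of the disc. It satisfies $h(0)=1$, and $\arg h=\pm\pi\alpha/2$ almost everywhere on $\mathbb T$. Put $g=h-\cos(\pi\alpha)\,\bar h$. Then
$$|g|=\sin(\pi\alpha)\,|h|,\qquad P_+g=h-\cos\pi\alpha .$$
As $\alpha\uparrow1/r$ we have $\|h\|_r\to\infty$, and so $\|P_+g\|_r/\|g\|_r\to1/\sin(\pi/r)$. Hence $D_p\ge1/\sin^2\frac{\pi}{2q}$. This completes the proof of (1).

Note that in this example the maps $T_m$ of §5.2 are unital, trace preserving, completely positive Schur multipliers. So the lower bound already holds within that class.

### 5.4. Parts (a) and (b)

Put $\theta=\frac{\pi}{2q}\le\frac\pi4$, $c=\cos\theta$ and $s=\sin\theta$.

If $q$ is an integer, then $d=0$ and $K(q)=\big(\frac{2c}{2sc}\big)^2=s^{-2}$. This proves (a). It also proves the sharpness statement in Theorem 2, because by §5.1 any constant valid in (2) is an upper bound for $A_p$.

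For general $q\ge2$,
$$K(q)-\frac1{s^2}\le\frac{(1+c)^2-4c^2}{4s^2c^2}=\frac{1+3c}{4c^2(1+c)}<1,$$
since $1+3c<2(1+c)$ and $4c^2\ge2$. Finally, $\sin\theta\le\theta\le\tan\theta$ gives $\theta^{-2}\le s^{-2}\le\theta^{-2}+1$. This proves (b).

### 5.5. Part (c)

We use three facts from [JX2, §2 and Proposition 2.5].

* The norm of $(x_n)$ in $L_p(\mathcal M;\ell_\infty)$ is the infimum of $\|a\|_{2p}\sup_n\|u_n\|_\infty\|b\|_{2p}$ over all factorizations $x_n=au_nb$.
* For a positive sequence, this norm is the least $L_p$-norm of a common majorant.
* These spaces form a complex interpolation scale in $p$, isometrically.

We first show that $\log C_p$ is a convex function of $1/p$. Let $T$ be as in the definition of $C_p$ and write $M_n=M_n(T)$. Let $\mathcal A$ be the span of finitely many orthogonal projections $e_j$ of finite trace. For $x=\sum c_je_j\in\mathcal A$,
$$\begin{pmatrix}M_n|x|&M_nx\\ M_nx^*&M_n|x|\end{pmatrix}=\sum_j\begin{pmatrix}|c_j|&c_j\\ \bar c_j&|c_j|\end{pmatrix}\otimes M_ne_j\ge0 .$$
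Hence, if $M_n|x|\le a$ for all $n$, then $M_nx=a^{1/2}u_na^{1/2}$ with contractions $u_n\in\mathcal M$. So for every $p$, the linear map $x\mapsto(M_nx)_n$ has norm at most $C_p$ from $L_p(\mathcal A)$ to $L_p(\mathcal M;\ell_\infty)$.

The positive elements of such algebras $\mathcal A$ are dense in $L_p^+(\mathcal M)$. Complex interpolation and Lemma 3 therefore give the claimed convexity.

Now let $n=\lfloor q\rfloor\ge2$ and $\varphi(u)=-2\log\sin(\pi u/2)$. By (a), $\log C_p=\varphi(1/q)$ when $1/q$ is an endpoint of the interval $I=[\frac1{n+1},\frac1n]$. By convexity, $\log C_p$ lies below the chord of $\varphi$ over $I$.

Since $\sin t\ge3t/\pi$ on $[0,\pi/6]$, we have on $I$
$$\varphi''(u)=\frac{\pi^2}{2\sin^2(\pi u/2)}\le\frac{\pi^2}{2\sin^2\frac{\pi}{2(n+1)}}\le\frac{2\pi^2(n+1)^2}9 .$$
So the chord exceeds $\varphi$ by at most
$$\frac18|I|^2\max_I\varphi''\le\frac{\pi^2}{36n^2}.$$
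As $e^{\pi^2/144}<1.071$, this proves (c). ∎

## 6. Two consequences

**Corollary 6.** *Let $1<p\le2$ and let $T$ be a positive contraction of $L_p(\mathcal M)$. Then*
$$\big\|(M_n(T)x)_n\big\|_{L_p(\mathcal M;\ell_\infty)}\le K(q)\,\|x\|_p$$
*for all selfadjoint $x$. If $T$ is $2$-positive, this holds for all $x\in L_p(\mathcal M)$. In both statements the constant is best possible when $q$ is an integer.*

*Proof.* By Theorem 1, choose $a,b\ge0$ of norm at most $K(q)\|x\|_p$ such that $M_n(T)|x^*|\le a$ and $M_n(T)|x|\le b$ for all $n$. If $x=x^*$, take $a=b$. We claim that
$$\begin{pmatrix}a&M_n(T)x\\ M_n(T)x^*&b\end{pmatrix}\ge0 .$$
For selfadjoint $x$ this follows from $-a\le M_n(T)x\le a$. For $2$-positive $T$ it follows from the positivity of $\begin{pmatrix}|x^*|&x\\x^*&|x|\end{pmatrix}$.

Hence $M_n(T)x=a^{1/2}u_nb^{1/2}$ with contractions $u_n\in\mathcal M$, which is the required factorization. Sharpness follows from the completely positive examples of §§5.2–5.3. ∎

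For a positive $T$ and a general $x$, splitting $x$ into real and imaginary parts gives the constant $2K(q)$.

**Corollary 7.** *Let $1<p\le2$ and let $(T_t)_{t\ge0}$ be a strongly continuous semigroup of positive contractions of $L_p(\mathcal M)$. Then the averages $\frac1t\int_0^tT_s\,ds$, $t>0$, satisfy the maximal inequality with constant $K(q)$.*

*Proof.* For each $t>0$, this average is the strong limit of $M_{\lfloor t/h\rfloor}(T_h)$ as $h\downarrow0$. Apply Theorem 1 to $T_h$ and use Lemma 3. ∎

It remains open whether the lower bound in (1) is the exact value of $D_p$, $C_p$ or $A_p$ for non-integer $q>2$.
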